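\documentclass{amsart}
\usepackage{amsmath, amssymb}

\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]
  {\renewcommand\theinnercustomthm{#1}\innercustomthm}
  {\endinnercustomthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{corollary*}{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{definition*}{Definition}

\def\AES{\operatorname{AES}}
\def\PGL{\operatorname{PGL}}
\def\GL{\operatorname{GL}}
\def\sym{\operatorname{Sym}}
\def\diag{\operatorname{diag}}
\def\SR{\operatorname{SR}}
\def\MC{\operatorname{MC}}
\def\E{\mathbb E}
\def\D{\mathcal D}
\def\R{\mathcal R}
\def\one{\mathbf 1}

\title[Independence of AES ciphertexts]{Independence of AES ciphertexts and\\ a problem of Liu-Tessaro-Vaikuntanathan}
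\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{94A60, 60B15, 20B20, 11T71}


\begin{document}

\begin{abstract}
The AES with independent round keys is known to be almost pairwise independent.
For three or more plaintexts, bounds have been available only after randomising the S-box or deleting mixing layers.
Here the unmodified round function is treated.
It is shown that $32$ rounds are $2^{-128}$-close to $3$-wise independent and that $728$ rounds are $2^{-128}$-close to $4$-wise independent, and an explicit bound is given for every $t\leq 64$.
The case of three plaintexts rests on the triple transitivity of $\PGL_2$ on the projective line.
From four plaintexts on, the cross-ratio is an obstruction, and it is overcome by comparing the symmetries of two consecutive S-box layers.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

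\noindent
A block cipher is meant to look like a random permutation.
Proving this against all efficient adversaries is out of reach, but one can hope to prove it against all adversaries who see only a few plaintext-ciphertext pairs.
This point of view, advocated for instance in~\cite{HMMR}, leads to the following notion.

\begin{definition*}[Almost independence]
A random permutation $\sigma$ of a finite set is {\em $\varepsilon$-close to $t$-wise independent} if, for all distinct $x^1,\dots,x^t$, the law of $(\sigma x^1,\dots,\sigma x^t)$ is within total variation distance $\varepsilon$ of the uniform law on $t$-tuples of distinct elements.
\end{definition*}

The case $t=2$ governs differential cryptanalysis, while attacks of boomerang type already involve four texts.
Liu, Tessaro and Vaikuntanathan~\cite{LTV} initiated the study of this property for the Advanced Encryption Standard.
Write $\AES_r$ for the random permutation of $\{0,1\}^{128}$ given by $r$ rounds of the AES with $r+1$ independent uniform round keys.
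The problem is to find, for a given $t$, a number of rounds that makes $\AES_r$ almost $t$-wise independent, the customary target being $\varepsilon=2^{-128}$.
What is known falls under three headings:
\begin{itemize}
\item
{\em Two plaintexts.}
About $9000$ rounds were shown to suffice in~\cite{LTV}.
This was brought down to $40$ by Dinur~\cite{Dinur}, and to $20$ by Beyne, Leander and Sch\"utt~\cite{BLS}.
\item
{\em Random S-boxes.}
Liu, Pelecanos, Tessaro and Vaikuntanathan~\cite{LPTV} treat larger $t$ for networks whose S-boxes are secret random permutations.
\item
{\em Censored ciphers.}
A random S-box can be simulated by iterating the true one many times with fresh keys, see~\cite{LPTV, inversewalk}.
This gives results for variants of the cipher from which most of the mixing layers have been removed.
\end{itemize}
For the AES round function itself, the problem has to our knowledge remained open for every $t\geq 3$.
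The rounds generate the alternating group~\cite{Wernsdorf}, but that fact provides no usable rate of convergence.

We solve the problem for all $t\leq 64$.
For three plaintexts the answer is of the same size as for two:

\begin{customthm}{A}
\label{A}
$\AES_{32}$ is $2^{-128}$-close to $3$-wise independent.
Moreover, the probability that $\AES_{48}$ takes three given distinct plaintexts to three given distinct ciphertexts is within a factor $1\pm 2^{-128}$ of its value for a uniformly random permutation.
\end{customthm}

The second assertion allows the texts to be chosen adaptively:

\begin{corollary*}
An adversary who makes three adaptive encryption or decryption queries, with unlimited computing power, distinguishes $\AES_{48}$ from a uniformly random permutation with advantage at most $2^{-128}$.
\end{corollary*}

\begin{proof}
We may assume that the adversary is deterministic and asks no query whose answer it already knows.
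A transcript then specifies three values of the permutation, and it occurs exactly when the permutation takes those values.
By Theorem~\ref{A}, the probabilities of any transcript in the two experiments agree up to a factor $1\pm2^{-128}$.
Now sum over the accepting transcripts.
\end{proof}

For more plaintexts we obtain:

\begin{customthm}{B}
\label{B}
For each column of the table
$$
\begin{array}{c|cccccc}
t&3&4&8&16&32&64\\ \hline
\Lambda_t&10^{-9}&0.354&0.411&0.501&0.643&0.855\\
r_t&32&728&1648&4200&13000&73000
\end{array}
$$
and each $m\geq0$, the cipher $\AES_{4m+4}$ is $2^{64t-113}\Lambda_t^m$-close to $t$-wise independent.
In particular, $\AES_{r_t}$ is $2^{-128}$-close to $t$-wise independent.
\end{customthm}

Values of $t$ missing from the table are covered by the next larger entry.
Both theorems are deduced in Section~\ref{section-aes} from a single spectral estimate, which holds uniformly in the plaintexts:

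\begin{customthm}{C}
\label{C}
For $t$ and $\Lambda_t$ as in the table, the transition operator of $\AES_4$ on $t$-tuples of distinct states has norm at most $\Lambda_t$ on the functions of mean zero.
\end{customthm}

Here is how the proof goes.
Apart from an $\mathbb F_2$-affine map, the S-box is inversion in the field $F$ with $256$ elements.
Except at $0$, inversions and key additions are M\"obius transformations, something that has long been noted in cryptanalysis~\cite{Courtois}.
So a keyed S-box is approximately a step of a random walk on $\PGL_2(F)$.
That group is $3$-transitive on the projective line, and we deduce that one S-box already contracts strongly on triples.
We then show that a contraction by a small factor $\lambda$ in each word becomes a contraction by roughly $\lambda^4$ across a mixing layer.
The nested structure of four AES rounds lets us use this twice.
The approach through operator norms and patterns of equalities follows~\cite{LPTV, BLS, Dinur}, and the fourth power is analogous to the bound of Hong et al.~\cite{Hong} on differential probabilities.

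On four points the first step fails, because $\PGL_2(F)$ preserves the cross-ratio.
What survives is that a function which is not contracted by an S-box must be nearly invariant under scalar multiplication of that byte.
Conjugating by the scalings of the next S-box layer, we produce a group of nonlinear shears under which such a function is again nearly invariant, and this turns out to be impossible.
Estimating angles between spaces of invariant vectors in this way is a technique from the study of property~(T), see~\cite{Kassabov, CK}.
It gives a spectral gap for two rounds on one column, which is then amplified as before.

The limits of these results should be stated.
As in all the work cited above, the round keys are independent, and our numbers of rounds exceed the $10$ to $14$ of the standard.
We prove no bound for $t>64$, and we do not expect the entries of the table for $t\geq4$ to be close to optimal.
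On the other hand, no computer search is involved: the only computation is the evaluation of a few closed formulas.

The paper is arranged as follows.
Section~\ref{section-prelim} sets up the operators and describes the cipher.
Section~\ref{section-sbox} treats a single S-box, and Section~\ref{section-mix} the effect of a mixing layer.
The argument for four or more points is in Section~\ref{section-column}.
The pieces are assembled in Section~\ref{section-aes}.

\bigskip
\section{Some preliminaries on random permutations}
\label{section-prelim}

\subsection{Averages}
Let $W$ be a finite set with at least $t$ elements.
We write $(x^1,\dots,x^t)$ for an element of $W^t$, and call the $x^i$ its {\em points}.
Its {\em pattern} is the partition of $\{1,\dots,t\}$ that records which points are equal.
The set of tuples with distinct points is denoted by $W^{(t)}$, and any other tuple is said to have a {\em collision}.

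Give $W^t$ the uniform probability measure.
A permutation $\sigma$ of $W$ acts unitarily on $L^2(W^t)$ by $(\sigma f)(x)=f(\sigma^{-1}x^1,\dots,\sigma^{-1}x^t)$.
By an {\em average on $W$} we mean a convex combination of permutations.
The average attached to a random permutation takes the density of a random tuple to the density of its image, and composing independent random permutations multiplies their averages.
The uniform average over a subgroup is the orthogonal projection onto its invariants.
In particular, the average $\Pi$ over $\sym(W)$ is the projection onto the functions that depend only on the pattern.

\begin{definition}
For an average $X$ on $W$, let $\lambda_t(X)$ be the operator norm of $X-\Pi$ on $L^2(W^t)$.
\end{definition}

As $X\Pi=\Pi X=\Pi$, the quantity $\lambda_t$ is submultiplicative, and it is unchanged when $X$ is composed on either side with a fixed permutation.

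Let $H_s\subseteq L^2(W^s)$ be the space of functions supported on $W^{(s)}$ whose sum over $x^1$ vanishes for every value of $(x^2,\dots,x^s)$.
It is $\sym(W)$-invariant.

\begin{lemma}
\label{harmonic}
The number $\lambda_t(X)$ is the norm of $X$ on the functions of mean zero supported on $W^{(t)}$.
It is also the maximum of the norms of $X$ on $H_1,\dots,H_t$.
\end{lemma}

\begin{proof}
Sorting tuples by pattern writes the representation $L^2(W^t)$ as an orthogonal sum of copies of the $L^2(W^{(s)})$, for $1\leq s\leq t$.
The orthogonal complement of $H_s$ in $L^2(W^{(s)})$ consists of the functions that do not depend on $x^1$, and so is a copy of $L^2(W^{(s-1)})$.
By induction, the part of $L^2(W^{(s)})$ of mean zero is a copy of $H_1\oplus\dots\oplus H_s$.
Both assertions follow.
\end{proof}

The four co-ordinates of an element of $W^4$ are its {\em words}, and are indexed by subscripts.
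We identify $L^2\big((W^4)^t\big)$ with $L^2(W^t)^{\otimes4}$, so that $X^{\otimes4}$ applies $X$ independently to each word.

\subsection{Mixing layers}
Suppose $W$ is an $\mathbb F_2$-vector space.
An additive bijection $L$ of $W^4$ is {\em MDS} if, for every $d\neq0$, at least five of the eight words of $(d,Ld)$ are nonzero.
Equivalently, any four of the eight words determine $d$.
We will use the following immediate consequences.
The inverse of $L$ is MDS.
When $d$ is uniform, any four of the eight words are independent and uniform.
Each word of $Ld$ is an injective function of each word of $d$, when the other words of $d$ are fixed.

\subsection{The cipher}
Let $F=\mathbb F_{256}$.
A state of the AES is a $4\times4$ array over $F$, which we also view as an element of $(F^4)^4$ whose words are the columns.
A round consists of the following steps~\cite{DR}.
\begin{itemize}
\item
A round key is added.
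\item
The map $x\mapsto\alpha(I(x))+c$ is applied to each entry.
Here $I(x)=x^{254}$ is inversion extended by $I(0)=0$, the map $\alpha$ is an $\mathbb F_2$-linear bijection of $F$, and $c$ is a constant.
\item
The entries are permuted by a map $\SR$ that sends the four entries of each column to four different columns.
\item
The map $\MC$ multiplies each column by an MDS matrix $M\in\GL_4(F)$.
\end{itemize}
One more key is added after the last round.
Nothing else about $\alpha$, $c$, $\SR$ or $M$ will be needed.
The standard omits the last $\MC$, which amounts to composing with a fixed permutation and does not affect our statements.

Let $A$ be the average over the translations of $F$, and put
$$B:=AIA,\qquad C:=(\alpha B)^{\otimes4}\,M\,(\alpha B)^{\otimes4}.$$
So $B$ is a self-adjoint average on $F$, and $C$ is the average on $F^4$ given by what is called a {\em super box} in~\cite{DR2}.
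Averaging over a round key is idempotent, absorbs the constant $c$, and commutes with additive bijections.
Hence the average attached to $\AES_r$ is $\R^r$, where $\R=\MC\cdot\SR\cdot(\alpha B)^{\otimes16}$.
Since $\SR$ commutes with $(\alpha B)^{\otimes 16}$, we have $\R^2=\MC\cdot\SR\cdot C^{\otimes4}\cdot\SR$, and so
\begin{equation}
\label{four}
\R^4=\MC\cdot\SR\cdot\big(C^{\otimes4}\,\widehat M\,C^{\otimes4}\big)\cdot\SR,\qquad\text{where }\widehat M:=\SR\cdot\MC\cdot\SR.
\end{equation}
As is well known, $\widehat M$ is an MDS map of $(F^4)^4$.
Indeed, if $d\neq0$ then some column entering $\MC$ is nonzero, and has at least five nonzero entries before and after $\MC$ together.
Those before come from different columns of $d$, and those after go to different columns of $\widehat Md$.

\bigskip
\section{Inversion and the projective line}
\label{section-sbox}

\noindent
Let $D$ be the average over the {\em scalings} $m_\kappa:x\mapsto\kappa x$, for $\kappa\in F^*$.
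It commutes with $A$ and with $I$, and hence with $B$.
Set
$$\eta_t:=\frac1{16}+\frac t{256}.$$

\begin{proposition}
\label{sbox}
\begin{itemize}
\item[(a)]
$\|B(1-D)\|\leq\eta_t$ on $L^2(F^t)$, for every $t$.
\item[(b)]
$\lambda_3(B)\leq\eta_3=19/256$.
\end{itemize}
\end{proposition}

\begin{proof}
As $\eta_t$ increases with $t$, sorting by patterns reduces us to functions supported on $F^{(t)}$.
Extend these by zero to the set of $t$-tuples of distinct points of $\mathbb P^1(F)$, and use counting measure.
The operators $A$ and $D$ act on this larger space, as does the M\"obius transformation $w:x\mapsto 1/x$.
Let $\widetilde B:=AwA$.

Write $\tau_k$ for translation by $k$.
For $k\neq0$ we have
$$w\,\tau_k\,w=\tau_{1/k}\,m_{1/k^2}\,w\,\tau_{1/k}$$
in $\PGL_2(F)$, since both sides are $x\mapsto x/(1+kx)$.
As $k\mapsto1/k^2$ permutes $F^*$, averaging over $k\in F$ gives
$$\widetilde B^2=\tfrac1{256}A+\tfrac{255}{256}D\widetilde B.$$
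So the self-adjoint operator $\widetilde B$ has norm at most $1/16$ on the kernel of $D$.
On the range of $D$ its nonzero eigenvalues are among $1$ and $-1/256$.
An eigenvector for $1$ is fixed by $w$ and by all translations and scalings, hence by $\PGL_2(F)$.
When $t=3$ it is therefore constant, by triple transitivity.
Thus $\|\widetilde Bf\|\leq\|f\|/16$ if $Df=0$, and also if $t=3$ and $f$ has mean zero.

It remains to compare $B$ with $\widetilde B$.
Let $Z\subseteq F^{(t)}$ be the set of tuples that contain~$0$.
The maps $I$ and $w$ agree on $F^{(t)}\setminus Z$, while $w$ takes $Z$ out of $F^{(t)}$.
Hence
$$Bf=\one_{F^{(t)}}\widetilde Bf+A\one_ZI\one_ZAf.$$
Exactly $t$ of the $256$ translates of a tuple lie in $Z$, so $\|\one_ZA\|^2=\|A\one_ZA\|=t/256$.
The last term therefore has norm at most $t\|f\|/256$.
\end{proof}

\begin{remark}
Part~(b) has no analogue for four points.
Let $f$ be a unit vector of mean zero on $F^{(4)}$ that depends only on the cross-ratio.
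Then $Af=f$, and $If$ agrees with $f$ outside $Z$.
So $\langle Bf,f\rangle\geq1-2\|\one_Zf\|^2=31/32$.
\end{remark}

\bigskip
\section{Passing through a mixing layer}
\label{section-mix}

\noindent
In this section $W$ is an $\mathbb F_2$-vector space with $Q\geq256$ elements, $L$ is an MDS map of $W^4$, and $3\leq t\leq Q$.
We put
$$p:=\binom t2\frac1{Q-t+1},$$
and assume that $p\leq0.012$.
Let $x$ be a uniformly random $t$-tuple of elements of $W^4$, let $y:=Lx$, and let $\D:=(W^4)^{(t)}$.
We speak of the four {\em input words} of $x$ and the four {\em output words} of $y$.
Each is a uniform element of $W^t$, and so has a collision with probability at most $p$.

The following lemma says that collisions on one side of $L$ remain unlikely even when a good deal is known about the other side.
Let
$$e(j,k):=\max\{4-j-k,\ 2-j,\ 0\}.$$

\begin{lemma}
\label{collisions}
Let $J,K$ be disjoint sets of $j$ and $k$ input words, and $K'$ a set of $k'$ output words.
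Condition on the values of the words in $J$ and on the patterns of the words in $K$.
Then the probability that $x\in\D$ and every word in $K'$ has a collision is at most $p^{\min\{k',e(j,k)\}}$.
The same holds with input and output exchanged.
\end{lemma}

\begin{proof}
Given the values of the words in $J\cup K$, any $4-j-k$ output words are independent and uniform.
This gives the exponent $\min\{k',4-j-k\}$.
It remains to obtain the exponent $\min\{k',2-j\}$ when $j\leq1$.

Condition further on the patterns of all the input words outside $J$.
This decides whether $x\in\D$, and we may assume that it is.
The words outside $J$ are still independent, and in each of them the blocks of the pattern receive distinct random values.
Given everything else, the value of one block is uniform on a set of size at least $1/\delta$, where $\delta:=1/(Q-t+1)$.

Let $d\neq0$ be the difference of two of the points of $x$, and fix an output word~$i$.
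We claim that $(Ld)_i=0$ with probability at most $\delta$.
If $d$ is supported in $J$ then it has only one nonzero word, and so $Ld$ has no zero word.
Otherwise some $d_l$ with $l\notin J$ is the sum of the values of two different blocks, and $(Ld)_i$ is an injective function of either value.
This proves the claim.
Summing over pairs of points, word $i$ has a collision with probability at most $p$.

Now suppose $j=0$.
Let $d,d'$ be two such differences, possibly the same, and let $i\neq i'$.
We claim that $(Ld)_i=(Ld')_{i'}=0$ with probability at most $\delta^2$.
Each of $d_l,d'_l$ is either zero or the sum of the values of two blocks.
Suppose that, for some~$l$, some block occurs in just one of them, say in $d_l$.
The event $(Ld')_{i'}=0$ has probability at most $\delta$ and does not involve the value of that block.
Given everything else, at most one value of the block makes $(Ld)_i=0$.
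So the claim holds in this case.
In the remaining case $d=d'$.
We may assume that $d$ has two nonzero words $d_l,d_{l'}$, as otherwise $Ld$ has no zero word.
The other two words of $d$, together with the equations $(Ld)_i=(Ld)_{i'}=0$, determine $d_l$ and $d_{l'}$.
These are independent, and each takes a prescribed value with probability at most $\delta$.
This proves the claim.
Summing over the choices of $d$ and $d'$, the words $i$ and $i'$ both have collisions with probability at most $p^2$.
\end{proof}

We can now bound the effect of two layers of averages separated by $L$.
Part~(a) will be used for bytes, and part~(b) for columns.

\begin{proposition}
\label{mix}
Suppose $X$ is an average on $W$ with $\lambda_t(X)\leq\lambda$, where $0<\lambda<1$.
Let $X':=X^{\otimes4}LX^{\otimes4}$.
\begin{itemize}
\item[(a)]
$\lambda_t(X')\leq(1-\sqrt p)^{-4}\big(10p^{5/2}+\sqrt\Sigma\big)$, where
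$$\Sigma:=101p^4+513\lambda^2p^3+782\lambda^4p^2+422\lambda^6p+80\lambda^8+\frac{448\lambda^{10}}{1-\lambda^2}.$$
\item[(b)]
If $\sqrt p\leq\lambda/100$ then $\lambda_t(X')\leq\lambda^4+22(1+\lambda)\lambda^3\sqrt p$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $H$ be the space of functions of mean zero supported on $\D$.
It is preserved by every linear combination of permutations of $W^4$.
For $z\in\mathbb C$, put $N(z):=\Pi+z(1-\Pi)$ on $L^2(W^t)$, and consider the operator
$$\Phi(z):=N(z)^{\otimes4}\,L\,N(z)^{\otimes4}=\sum_{m=0}^8z^m\Phi_m$$
on $H$.
We have $X=UN(\lambda)=N(\lambda)U$, where $U:=\Pi+\lambda^{-1}(X-\Pi)$ has norm at most $1$.
By Lemma~\ref{harmonic}, it follows that $\lambda_t(X')\leq\|\Phi(\lambda)\|$.

\begin{claim}
\label{levels}
Let $w_0=101p^4$, $w_1=513p^3$, $w_2=782p^2$, $w_3=422p$, $w_4=80$, and $w_m=448$ for $m\geq5$.
Then for all scalars $c_0,\dots,c_8$,
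$$\Big\|\sum_mc_m\Phi_m\Big\|\leq(1-\sqrt p)^{-4}\Big(10p^{5/2}|c_0|+\Big(\sum_m|c_m|^2w_m\Big)^{1/2}\Big).$$
\end{claim}

\begin{proof}[Proof of Claim~\ref{levels}]
Write $\varphi\in L^2(W^t)$ as $b+\rho+(1-\Pi)\varphi$, where the constant $b$ is the value of $\Pi\varphi$ on $W^{(t)}$.
So $\rho$ depends only on the pattern and is supported on tuples with a collision.
Since $|\E\rho|\leq\sqrt p\,\|\rho\|$, we have $\|\Pi\varphi\|^2\geq(1-\sqrt p)(|b|^2+\|\rho\|^2)$.
Hence the squared norms of the three parts add up to at most $\|\varphi\|^2/(1-\sqrt p)$.

Let $f,g\in H$ be unit vectors, and view $f$ as a function of $x$ and $g$ as a function of~$y$.
Decomposing each of the four input words as above gives $f=\sum f_{J,K}$, over disjoint sets $J,K$ of input words.
Here we take the part $(1-\Pi)\varphi$ in the words of $J$, the part $\rho$ in the words of $K$, and the constant part elsewhere.
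Thus:
\begin{itemize}
\item
$f_{J,K}$ depends only on the values of the words in $J$ and the patterns of the words in $K$,
\item
it vanishes unless every word in $K$ has a collision,
\item
it has mean zero if $J\neq\emptyset$, and
\item
$\sum\|f_{J,K}\|^2\leq(1-\sqrt p)^{-4}$.
\end{itemize}
Decompose $g=\sum g_{J',K'}$ similarly using the output words.
For each fixed $J$, the sum $\sum_Kf_{J,K}$ lies in $H$.
Therefore
$$\langle\Phi_mf,g\rangle=\sum_{|J|+|J'|=m}\ \sum_{K,K'}\E\big[\one_\D\,f_{J,K}\,\overline{g_{J',K'}}\big].$$
Write $j,k,j',k'$ for the sizes of the four sets, so that $m=j+j'$.
Let $n:=j+k+j'+k'$.
Call a term {\em small} if $n\leq4$ and {\em large} if $n\geq5$.

In a small term $f_{J,K}$ and $g_{J',K'}$ are independent, so the term equals
$$\E f_{J,K}\cdot\E\overline{g_{J',K'}}-\E\big[\one_{\D^c}\,f_{J,K}\,\overline{g_{J',K'}}\big].$$
The products of means vanish unless $J=J'=\emptyset$, and in that case their sum over all $K,K'$ is zero.
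So their sum over the small terms is minus their sum over the $\binom85+\binom86+\binom87+\binom88=93$ large terms with $m=0$.
As $|\E f_{\emptyset,K}|\leq p^{k/2}\|f_{\emptyset,K}\|$, and likewise for $g$, this sum is at most $\sqrt{93}\,p^{5/2}(1-\sqrt p)^{-4}$ in absolute value.
That accounts for the first summand in the claim.

We will bound each remaining expectation by $\sqrt\omega\,\|f_{J,K}\|\,\|g_{J',K'}\|$ for some {\em weight}~$\omega$.
By Cauchy--Schwarz, it then suffices to check that the weights with $j+j'=m$ add up to at most $w_m$.

Given the values of $j+k$ input words, $\D^c$ has probability at most $\binom t2Q^{j+k-4}$, and similarly for output words.
So, by Cauchy--Schwarz, a small term can be given the weight $\binom t2^2Q^{n-8}$.
This is at most $\frac19p^4Q^{n-4}$, because $1/Q\leq p/3$.
There are $\binom8n\binom nm$ terms with given $n$ and $m$.
The small terms thus have total weight at most $8\binom4mp^4$.

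For a large term, both $K$ and $K'$ consist of words with collisions wherever the integrand is nonzero.
By Cauchy--Schwarz and Lemma~\ref{collisions}, it can be given the weight $p^{u+u'}$, where
$$u=\min\{k',e(j,k)\},\qquad u'=\min\{k,e(j',k')\}.$$
There are three cases.
\begin{itemize}
\item[(i)]
If $u=k'$ and $u'=k$, then $u+u'=n-m\geq5-m$.
\item[(ii)]
If $u=k'$ and $u'=e(j',k')$, then $u+u'\geq4-j'$.
This is at least $4-m$, and at least $5-m$ if $j\geq1$.
The same holds with the two sides exchanged.
\item[(iii)]
If $u=e(j,k)$ and $u'=e(j',k')$, then $u+u'\geq(2-j)+(2-j')=4-m$.
If $k\leq1$ then $e(j,k)\geq3-j$, so $u+u'\geq5-m$; likewise if $k'\leq1$.
\end{itemize}
So the weight is always at most $p^{4-m}$.
It is at most $p^{5-m}$ unless $jj'=0$, or $j,j'\geq1$ and $k,k'\geq2$.
The large terms of these two exceptional kinds are counted in the first two rows below, and all the terms in the third.
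$$
\begin{array}{c|ccccc}
m&0&1&2&3&4\\ \hline
jj'=0&93&2\cdot4\cdot64&2\cdot6\cdot42&2\cdot4\cdot26&2\cdot15\\
j,j'\geq1,\ k,k'\geq2&0&0&16\cdot16&2\cdot16\cdot6&6\cdot6\\
\binom8m2^{8-m}&256&1024&1792&1792&1120
\end{array}
$$
(In the first row one chooses the side containing the $m$ words, then those words, and then at least $5-m$ of the other $8-m$ words.)
For $m\leq1$ every large term has $jj'=0$.
The total weights for $m=0,\dots,4$ are therefore at most
\begin{gather*}
93p^4+8p^4,\qquad512p^3+32p^4,\qquad760p^2+1792p^3+48p^4,\\
400p+1792p^2+32p^4,\qquad66+1120p+8p^4.
\end{gather*}
Since $p\leq0.012$, these are at most $w_0,\dots,w_4$.
For $m\geq5$ there are at most $448$ terms, each of weight at most $1$.
\end{proof}

Part~(a) is the claim with $c_m=\lambda^m$.

For part~(b), note that $\Phi(z)$ is unitary when $|z|=1$.
So on the unit circle the polynomial $\sum_{m\geq4}z^{m-4}\Phi_m$ has norm at most $1+\sum_{m\leq3}\|\Phi_m\|$.
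By the maximum principle the same bound holds at $z=\lambda$.
Hence
$$\|\Phi(\lambda)\|\leq\lambda^4+\sum_{m\leq3}(\lambda^m+\lambda^4)\|\Phi_m\|\leq\lambda^4+(1+\lambda)\sum_{m\leq3}\lambda^m\|\Phi_m\|.$$
Apply the claim to each $\Phi_m$ separately.
Using $\sqrt p\leq\lambda/100$, the last sum is at most
$$0.99^{-4}\big(11p^2+23\lambda p^{3/2}+28\lambda^2p+20.6\lambda^3\sqrt p\big)\leq22\lambda^3\sqrt p,$$
as desired.
\end{proof}

\bigskip
\section{Four or more points}
\label{section-column}

\noindent
For $t\geq4$ a single S-box hardly contracts at all, so Proposition~\ref{mix} is of no use at the level of bytes.
We instead prove a spectral gap for the super box directly.

\begin{theorem}
\label{column}
For $2\leq t\leq128$ we have $\lambda_t(C)^2\leq1-\gamma_t$, where
$$\gamma_t:=\frac12\,(1-\eta_t^2)^2\left(1-\sqrt{\frac{2t-1}{255}}\right)\left(1-\frac t{255}\right).$$
\end{theorem}

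Let $V:=F^4$.
By Lemma~\ref{harmonic} we may fix $s\leq t$ and bound the norm of $C$ on $H_s\subseteq L^2(V^s)$.
We first reduce to a statement about invariant vectors for a torus, and then study a group of shears.

\subsection{Reduction to a torus}
Let $\beta$ and $\Delta$ be the averages on $V$ that apply $\alpha B\alpha^{-1}$ and $\alpha D\alpha^{-1}$, respectively, to the first word.
Put $Z:=\Delta\beta=\beta\Delta$, a self-adjoint contraction.
Let
$$T:=\{M^{-1}\diag(\rho_1,\dots,\rho_4)M:\rho_i\in F^*\}\leq\GL(V),$$
and let $\Theta=M^{-1}D^{\otimes4}M$ be the average over $T$.
Define $\mu$ to be the norm of $\Theta Z^2\Theta$ on $H_s$.
That is, $\mu$ is the largest value of $\|Zg\|^2$ for $T$-invariant $g\in H_s$ with $\|g\|\leq1$.

\begin{lemma}
\label{reduce}
On $H_s$ we have $1-\|C\|^2\geq(1-\eta_t^2)^2(1-\mu)$.
\end{lemma}

\begin{proof}
Write $\eta=\eta_t$.
Proposition~\ref{sbox}(a) gives the operator inequalities
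$$M^{-1}(B^{\otimes4})^2M\leq\eta^2+(1-\eta^2)\Theta,\qquad\beta^2\leq\eta^2+(1-\eta^2)Z^2.$$
Now $C=\alpha^{\otimes4}B^{\otimes4}M(\alpha B\alpha^{-1})^{\otimes4}\alpha^{\otimes4}$, and $(\alpha B\alpha^{-1})^{\otimes4}$ is $\beta$ times another average.
So
$$\|C\|^2\leq\|B^{\otimes4}M\beta\|^2\leq\eta^2+(1-\eta^2)\|\beta\Theta\beta\|.$$
Finally, $\|\beta\Theta\beta\|=\|\Theta\beta^2\Theta\|\leq\eta^2+(1-\eta^2)\mu$.
\end{proof}

\subsection{A triangular pair}
The point of $T$-invariance is that it lets us replace the first word by any of its $T$-conjugates.
We choose one in a special position.

Let $\theta_i:=(M^{-1})_{1i}M_{i1}$.
These are nonzero because $M$ is MDS, and they add up to~$1$.
Put $\tau:=M^{-1}\diag(\theta_1^{-1},\dots,\theta_4^{-1})M\in T$.
As the characteristic is $2$,
$$\tau_{11}=\sum_i1=0,\qquad(\tau^{-1})_{11}=\sum_i\theta_i^2=1.$$
Let $e_1$ be the first basis vector of $V$, let $v:=\tau e_1$, and let $\ell(x):=(\tau^{-1}x)_1$.
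Then $v_1=0$ and $\ell(v)=\ell(e_1)=1$.
So every $x\in V$ can be written uniquely as
$$x=\alpha(a)e_1+\alpha(u)v+x',\qquad\text{with }a,u\in F\text{ and }x'_1=\ell(x')=0.$$
In these co-ordinates $x_1=\alpha(a)$ and $\ell(x)=\alpha(a+u)$.
All the maps below fix $x'$, and we omit it.

The averages $\beta$ and $\Delta$ are now simply $B$ and $D$ acting on the co-ordinate $a$.
The conjugate $\Delta':=\tau\Delta\tau^{-1}$ is the average, over $\kappa\in F^*$, of the maps
$$x\longmapsto x+\alpha\big((\kappa+1)(a+u)\big)v,\qquad\text{that is,}\qquad(a,u)\longmapsto\big(a,\ \kappa u+(\kappa+1)a\big).$$
Notice that $\alpha$ has disappeared.

Let $P$ be the average over the group of {\em shears} $(a,u)\mapsto(a,u+h(a))$, where $h$ ranges over all functions $F\to F$.
This group is normalised by the permutations of the co-ordinate $a$, and by the maps just displayed.
So the projection $P$ commutes with $Z$ and with $\Delta'$.

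\begin{lemma}
\label{angle}
$\displaystyle\|\Delta'Z(1-P)\|^2\leq\frac{2t-1}{255}$.
\end{lemma}

\begin{proof}
We work on the range of $1-P$ in $L^2(V^s)$, and bound the norm of $Z\Delta'Z$.
For $\nu\in F$ let $S_\nu$ be the linear shear $u\mapsto u+\nu a$, and let $Y$ be the average of all the $S_\nu$.
The map $u\mapsto\kappa u$ commutes with $Z$ and $P$.
Hence
$$\|Z\Delta'Z\|\leq\frac1{255}\sum_{\kappa\in F^*}\|ZS_{\kappa+1}Z\|.$$
The term $\kappa=1$ contributes at most $1/255$.
The $S_\nu$ with $\nu\neq0$ are conjugate under scalings of $a$, and $Z$ absorbs those scalings.
So for $\nu\neq0$,
$$ZS_\nu Z=\tfrac1{255}\big(256\,ZYZ-Z^2\big).$$
Both $ZYZ$ and $Z^2$ are positive, and $\|Z^2\|\leq1$.
It therefore suffices to show that $\|ZYZ\|\leq(2t-2)/256$.
As $Z=DB=BD$ on the co-ordinate $a$, we may bound $\|BYB\|$ instead.

Take the Fourier transform in $(u^1,\dots,u^s)$, and fix a frequency $\xi\in F^s$.
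Then $Y$ is multiplication by the indicator function of $\sum_i\xi^ia^i=0$.
For $z\in F$, let $\xi_z$ be the sum of the $\xi^i$ with $a^i=z$.
Then $1-P$ is multiplication by the indicator function of the set of $(a^1,\dots,a^s)$ for which some $\xi_z$ is nonzero.

If $\sum_i\xi^i\neq0$ then $AYA=A/256$, and we are done.
Suppose $\sum_i\xi^i=0$.
Then $Y$ commutes with $A$, so $BYB\leq A(IYI)A$.
The right-hand side is $A$ followed by multiplication by the proportion of $k\in F$ for which
$$\sum_z\xi_z\,I(z+k)=0.$$
Say that $n$ of the $\xi_z$ are nonzero, so that $2\leq n\leq t$.
Apart from the $n$ corresponding values $k=z$, any solution is a zero of the nonzero rational function $\sum_z\xi_z/(z+k)$.
Its numerator has degree at most $n-2$, since $\sum_z\xi_z=0$.
So there are at most $2t-2$ solutions.
\end{proof}

\subsection{Invariant vectors are far from the shears}
Next we see that $P$ nearly annihilates the vectors that we are interested in.

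\begin{lemma}
\label{shears}
If $g\in H_s$ is $T$-invariant then $\displaystyle\|Pg\|^2\leq\frac t{255}\|g\|^2$.
\end{lemma}

\begin{proof}
For $\rho\in T$ let $P_\rho:=\rho P\rho^{-1}$, so that $\|P_\rho g\|=\|Pg\|$.
This is the average of the maps $x\mapsto x+h(\phi(x))w$ over all $h:F\to F$, where $w:=\rho v$ and $\phi(x):=(\rho^{-1}x)_1$.
Note that $\phi(w)=0$.

Let $\Omega$ be the set of tuples with $\phi(x^1)\neq\phi(x^i)$ for all $i\geq2$.
Let $R$ be the projection on $L^2(V^s)$ that averages the first point alone along the line $Fw$.
Both $P_\rho$ and $R$ commute with $\one_\Omega$.
On $\Omega$ the shears can move the first point by any multiple of $w$ while fixing the others, so $P_\rho\one_\Omega=P_\rho R\one_\Omega$.
Hence
$$\|Pg\|^2\leq\|Rg\|^2+\|\one_{\Omega^c}g\|^2.$$

We now average over $\rho=M^{-1}\diag(\rho_i)M$.
For $d\in V$ we have
$$\phi(d)=\sum_i(M^{-1})_{1i}\,\rho_i^{-1}(Md)_i,\qquad\text{and}\qquad(Mw)_i=\rho_i\theta_i^{-1}M_{i1}.$$
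The entries of $M$ and $M^{-1}$ are nonzero, and the $\rho_i$ are independent and uniform in~$F^*$.
So a given nonzero vector is killed by $\phi$ with probability at most $1/255$, and a given nonzero linear form kills $w$ with probability at most $1/255$.

As $g$ is supported on tuples of distinct points, the first fact gives $\E\|\one_{\Omega^c}g\|^2\leq\frac{s-1}{255}\|g\|^2$.
As $g$ sums to zero over the first point, its Fourier expansion involves only frequencies whose first component is a nonzero linear form on $V$.
The projection $R$ retains such a frequency exactly when that form kills $w$.
So the second fact gives $\E\|Rg\|^2\leq\frac1{255}\|g\|^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{column}]
Let $\vartheta:=\sqrt{(2t-1)/255}\leq1$.
On the range of $1-P$, the operator $\Delta'+Z^2$ has the same norm as
$$\begin{pmatrix}\Delta'&\Delta'Z\\ Z\Delta'&Z^2\end{pmatrix},$$
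since they are $GG^*$ and $G^*G$ for $G(f,f')=\Delta'f+Zf'$.
By Lemma~\ref{angle} this norm is at most $1+\vartheta$.

Let $g\in H_s$ be a $T$-invariant unit vector.
As $\tau g=g$, we have $\|\Delta'g\|=\|\Delta g\|\geq\|Zg\|$.
Hence
$$2\|Zg\|^2\leq\big\langle(\Delta'+Z^2)g,g\big\rangle\leq2\|Pg\|^2+(1+\vartheta)\big(1-\|Pg\|^2\big).$$
By Lemma~\ref{shears} it follows that $1-\mu\geq\frac12(1-\vartheta)(1-t/255)$.
Now apply Lemma~\ref{reduce}.
\end{proof}

\bigskip
\section{The full cipher}
\label{section-aes}

\noindent
We begin with the spectral estimate, which in our notation says $\lambda_t(\R^4)\leq\Lambda_t$.

\begin{proof}[Proof of Theorem~\ref{C}]
By~(\ref{four}) we must bound $\lambda_t(C^{\otimes4}\widehat MC^{\otimes4})$.
We use Proposition~\ref{mix}(b) with $Q=2^{32}$, and so need a bound on $\lambda_t(C)$.

Suppose $t=3$.
By Proposition~\ref{sbox}(b), we can apply Proposition~\ref{mix}(a) to $X=\alpha B$ and $L=M$, with $\lambda=19/256$ and $p=3/254$.
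The six terms of $\Sigma$ are less than $10^{-6}$ times
$$1.966,\quad4.656,\quad3.311,\quad0.834,\quad0.074,\quad0.003.$$
So $\sqrt\Sigma<0.003294$.
Also $10p^{5/2}<0.000152$ and $(1-\sqrt p)^{-4}<1.5844$.
Hence $\lambda_3(C)\leq0.00546$.
At the level of columns we have $\sqrt p<2.65\cdot10^{-5}$, and Proposition~\ref{mix}(b) with $\lambda=0.00546$ gives
$$\lambda_3(\R^4)<8.89\cdot10^{-10}+0.96\cdot10^{-10}<10^{-9}.$$

For the other values of $t$ we use Theorem~\ref{column}.
The table below gives a lower bound $\gamma$ for $\gamma_t$, and upper bounds for the two terms in Proposition~\ref{mix}(b) when $\lambda=\sqrt{1-\gamma}$.
In each case $\sqrt p<0.0007$, so the hypothesis of that proposition holds.
$$
\begin{array}{c|ccccc}
t&4&8&16&32&64\\ \hline
\gamma&0.4056&0.3604&0.2957&0.2047&0.0897\\
\lambda^4&0.35332&0.4091&0.4961&0.6326&0.8287\\
22(1+\lambda)\lambda^3\sqrt p&0.00067&0.0017&0.0041&0.0101&0.0256
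\end{array}
$$
The sum of the last two rows is at most $\Lambda_t$.
\end{proof}

To pass to total variation we need a bound on the initial density.
Some rounds are saved by treating the first four separately, using the argument of~\cite{Hong}.

\begin{lemma}
\label{start}
For $t\geq2$, the probability that $\AES_4$ takes a given tuple of $t$ distinct states to a given tuple is at most $2^{-224}$.
\end{lemma}

\begin{proof}
Because of the last key, the first ciphertext is uniform and independent of the difference of the first two.
So it suffices to show that a nonzero difference goes to a given difference with probability at most $2^{-96}$.

Thanks to the key additions, differences evolve as a Markov chain, and each keyed box has a doubly stochastic transition matrix that fixes $0$.
Consider two layers of four independent boxes, separated by an MDS map $L$, and suppose that each box takes a nonzero difference to any given one with probability at most $\delta$.
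The probability of going from $a\neq0$ to $b$ is a sum, over the intermediate differences $d$, of products of eight transition probabilities.
A nonzero term requires $(d,Ld)$ to have the same support as $(a,b)$, and this support must have at least five words.
Fix four words of the support, and bound the corresponding factors by $\delta$.
The other four words of $(d,Ld)$ determine $d$, so the products of the remaining factors add up to at most $1$.
The probability is therefore at most $\delta^4$.

For inversion in $F$ one can take $\delta=4/256=2^{-6}$, by~\cite{Nyberg}.
Applying the above to $C$, and then to~(\ref{four}), gives $2^{-24}$ and then $2^{-96}$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{A} and~\ref{B}]
We take densities and norms with respect to the uniform probability measure on the set of $t$-tuples of distinct states, which has fewer than $2^{128t}$ elements.
Fix such a tuple $x$, and let $h$ be the density of its image under $\AES_4$.
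By Lemma~\ref{start} we have $h\leq2^{128t-224}$.
Since $h$ has mean $1$,
$$\|h-1\|\leq\|h\|\leq2^{64t-112}.$$
The image of $x$ under $\AES_{4m+4}$ has density $\R^{4m}h$.
By Theorem~\ref{C}, its total variation distance from the uniform law is at most
$$\tfrac12\|\R^{4m}(h-1)\|\leq2^{64t-113}\Lambda_t^m.$$
This is at most $2^{-128}$ once $m\log_2(1/\Lambda_t)\geq64t+15$, and that inequality holds for $m=r_t/4-1$ in each column of the table.
For instance, when $t=3$ and $m=7$ the bound is $2^{79}\cdot10^{-63}<2^{-130}$.
This proves Theorem~\ref{B} and the first assertion of Theorem~\ref{A}.

For the second assertion, fix a tuple $y$ of distinct ciphertexts, and let $h'$ be the density of its preimage under $\AES_4$.
Lemma~\ref{start} gives $\|h'-1\|\leq2^{64t-112}$ as before.
The probability that $\AES_{4m+8}$ takes $x$ to $y$, divided by the uniform probability, is
$$\langle\R^{4m}h,h'\rangle=1+\big\langle\R^{4m}(h-1),h'-1\big\rangle.$$
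The last term is at most $2^{128t-224}\Lambda_t^m$ in absolute value.
For $t=3$ and $m=10$ this is $2^{160}\cdot10^{-90}<2^{-128}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BLS}
T.~Beyne, G.~Leander, and I.~Sch\"utt.
Pairwise independence of AES-like block ciphers.
In {\em EUROCRYPT 2026}. Cryptology ePrint Archive, Paper 2025/1495.

\bibitem{CK}
P.-E.~Caprace and M.~Kassabov.
Tame automorphism groups with property (T) and alternating quotients.
{\em Trans. Amer. Math. Soc.}, 376, 2023.

\bibitem{Courtois}
N.~Courtois.
The inverse S-box, non-linear polynomial relations and cryptanalysis of block ciphers.
In {\em Advanced Encryption Standard -- AES 2004}, LNCS 3373. Springer, 2005.

\bibitem{DR}
J.~Daemen and V.~Rijmen.
{\em The Design of Rijndael}.
Springer, 2002.

\bibitem{DR2}
J.~Daemen and V.~Rijmen.
Understanding two-round differentials in AES.
In {\em SCN 2006}, LNCS 4116. Springer, 2006.

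\bibitem{Dinur}
I.~Dinur.
New techniques for analyzing differentials with application to AES.
Cryptology ePrint Archive, Paper 2025/1326.

\bibitem{Hong}
S.~Hong, S.~Lee, J.~Lim, J.~Sung, D.~Cheon, and I.~Cho.
Provable security against differential and linear cryptanalysis for the SPN structure.
In {\em FSE 2000}, LNCS 1978. Springer, 2001.

\bibitem{HMMR}
S.~Hoory, A.~Magen, S.~Myers, and C.~Rackoff.
Simple permutations mix well.
{\em Theoret. Comput. Sci.}, 348, 2005.

\bibitem{Kassabov}
M.~Kassabov.
Subspace arrangements and property T.
{\em Groups Geom. Dyn.}, 5, 2011.

\bibitem{LPTV}
T.~Liu, A.~Pelecanos, S.~Tessaro, and V.~Vaikuntanathan.
Layout graphs, random walks and the $t$-wise independence of SPN block ciphers.
In {\em CRYPTO 2023}. Cryptology ePrint Archive, Paper 2024/083.

\bibitem{inversewalk}
T.~Liu, A.~Pelecanos, S.~Tessaro, and V.~Vaikuntanathan.
How fast does the inverse walk approximate a random permutation?
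Cryptology ePrint Archive, Paper 2024/1795, version of November 2024.

\bibitem{LTV}
T.~Liu, S.~Tessaro, and V.~Vaikuntanathan.
The $t$-wise independence of substitution-permutation networks.
In {\em CRYPTO 2021}. Cryptology ePrint Archive, Paper 2021/507.

\bibitem{Nyberg}
K.~Nyberg.
Differentially uniform mappings for cryptography.
In {\em EUROCRYPT '93}, LNCS 765. Springer, 1994.

\bibitem{Wernsdorf}
R.~Wernsdorf.
The round functions of Rijndael generate the alternating group.
In {\em FSE 2002}, LNCS 2365. Springer, 2002.

\end{thebibliography}

\end{document}
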